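# Regularity and propagation of singularities for the relativistic heat equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a local regularity theorem for the relativistic heat equation in every dimension, for arbitrary nonnegative integrable data. The solution is smooth outside a closed null set. This set is a union of light rays issuing from a wave front set of the initial datum, so singularities obey a strong Huygens principle. For compactly supported data, every singularity travelling at a positive depth behind the front dies in finite time. We also prove a Harnack inequality on light cones, existence and uniqueness of the fundamental solution, and convergence to the Gaussian. The main tool is a pointwise form of the monotonicity of the Fisher information, localized in phase space.

## 1. Introduction

The relativistic heat equation of Rosenau [R] and Brenier [B] is

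$$\partial_t\rho=\operatorname{div}\frac{\rho\,\nabla\rho}{\sqrt{\rho^2+|\nabla\rho|^2}}\qquad\text{in }(0,\infty)\times\mathbb R^d.\tag{1.1}$$

It is the gradient flow of the entropy for the transport cost $c(\xi)=1-\sqrt{1-|\xi|^2}$; see McCann and Puel [MP]. Andreu, Caselles and Mazón [ACM1] proved that nonnegative data in $L^1\cap L^\infty$ have unique entropy solutions, and that these form an $L^1$-contraction semigroup. By a *solution* we mean a trajectory of this semigroup, extended by continuity to nonnegative $L^1$ data.

The equation degenerates where $|\nabla\log\rho|=\infty$. Solutions can have jumps, which move at speed one [ACMM, C2]. The basic regularity question is therefore where a solution is smooth.

### Previous results

- Caselles [C1] showed that a global bound on $\nabla\log\rho$ is preserved. Caillet and Santambrogio [CS], using the JKO scheme on convex domains, showed that every global concave modulus of continuity of $\log\rho$ is preserved, as are bounds on generalized Fisher informations.
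- Andreu, Caselles and Mazón [ACM2] obtained smoothness inside the support for a class of log-concave data with convex support. Under assumptions on the data, $\partial_t\rho$ is a measure [ACM2, C2].
- Carrillo, Caselles and Moll [CCM] recorded local regularity as an open question. For $d=1$ they proved smoothness inside the support for data that are positive and Lipschitz on an interval, and for some data vanishing at its endpoints.
- For $d=1$, Calvo, Campos, Caselles, Sánchez and Soler [CCCSS] proved that solutions with finitely many initial singularities, under some technical conditions, eventually become smooth inside their support.

The last two papers use the inverse distribution function, which is a one-dimensional tool. To my knowledge, no local regularity theorem for general data was known in any dimension. Global Harnack inequalities are known for the doubly nonlinear equations associated with power costs (see [AHS] and its references), but I know of none for (1.1).

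### New results

Throughout, $d\ge1$, $0\le\rho_0\in L^1(\mathbb R^d)$, $m=\int\rho_0>0$, and $\rho$ is the corresponding solution. Put

$$S=\operatorname{supp}\rho_0,\qquad \Omega=\{(t,x):\operatorname{dist}(x,S)<t\}.$$

A point of $(0,\infty)\times\mathbb R^d$ is **regular** if, in a neighbourhood of it, $\rho$ either vanishes or is a positive $C^\infty$ function. The other points form the **singular set** $\Sigma$, which is relatively closed.

**Definition.** The **wave front set** $\operatorname{WF}(\rho_0)\subset\mathbb R^d\times\mathbb S^{d-1}$ is defined by its complement. We have $(y,\omega)\notin\operatorname{WF}(\rho_0)$ if there are a neighbourhood $U$ of $y$, a constant $M\ge 0$ and a nonempty open set $\Xi\subset\{\xi:\xi\cdot\omega<0\}$ such that

$$\xi\cdot\nabla\rho_0\le M\rho_0\quad\text{in }\mathcal D'(U)\qquad\text{for all }\xi\in\Xi .$$

Thus $\operatorname{WF}(\rho_0)$ records the directions in which $\log\rho_0$ may drop infinitely steeply. It has no points over $y$ if, near $y$, $\rho_0$ vanishes or is positive and Lipschitz. For the indicator of a $C^1$ domain it contains only outer normals at boundary points.

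**Theorem A (structure of the singular set).** The set $\Sigma$ has Lebesgue measure zero. For every $(t,x)\in\Sigma$ there is $(y,\omega)\in\operatorname{WF}(\rho_0)$ such that

$$x=y+t\omega\qquad\text{and}\qquad(s,y+s\omega)\in\Sigma\quad\text{for all }0<s\le t .$$

In particular $(t,x)$ is regular whenever $\rho_0$ is zero, or positive and Lipschitz, near each point of the *sphere* $\partial B_t(x)$. Nothing is required inside the sphere. For example, if $S\subset\overline B_R$, then $\rho$ is smooth and positive on $\{|x|<t-R\}$.

**Theorem B (extinction of singularities).** Suppose $S$ is compact. For every $\delta>0$ there is $T<\infty$ such that $\rho$ is smooth and positive on

$$\{(t,x):\ t>T,\ \operatorname{dist}(x,S)<t-\delta\}.$$

**Corollary C.** Suppose $S$ is compact and convex. Assume that near $\partial S$ we have $\rho_0=fb$, where $f$ is positive and Lipschitz and $b=0$ outside $\operatorname{int}S$. Assume that in $\operatorname{int}S$ the function $b$ is positive, and is either log-concave or a nondecreasing locally Lipschitz function of $\operatorname{dist}(\cdot,\partial S)$.

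Then $\rho$ is smooth in $\Omega\cap\{t>T\}$ for some $T<\infty$. If $\rho_0$ is also positive and locally Lipschitz in $\operatorname{int}S$, then one can take $T=0$.

This gives, in all dimensions, the two phenomena found in [CCM] and [CCCSS] for $d=1$. In the first assertion $\rho_0$ is an arbitrary nonnegative integrable function away from $\partial S$. The time $T$ can be arbitrarily large (Remark 8.1).

**Theorem D (Harnack inequality).** For $0<s<t$ and almost every $(x,y)$ with $|x-y|<t-s$,

$$\rho(t,x)\ \ge\ \Big(\frac st\Big)^{d}\exp\Big(\sqrt{(t-s)^2-|x-y|^2}-(t-s)\Big)\,\rho(s,y).\tag{1.2}$$

Moreover $\rho=0$ almost everywhere outside $\Omega$, $\log\rho\in L^\infty_{\rm loc}(\Omega)\cap BV_{\rm loc}(\Omega)$, and

$$\|\rho(t)\|_\infty\le C_d\,m\max(t^{-d},t^{-d/2}),\qquad |D\rho(t)|(\mathbb R^d)\le m(1+d/t).$$

**Theorem E (fundamental solution and large times).**

1. There is a unique solution $\Gamma$ on $\{t>0\}$ with $\Gamma(t)\to\delta_0$ narrowly as $t\to0$. It vanishes for $|x|>t$. For $|x|<t$ it is smooth and satisfies
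$$\Gamma(t,x)\ge |B_t|^{-1}e^{\sqrt{t^2-|x|^2}-t}.$$
Also $\|\Gamma(t)-|B_t|^{-1}\mathbf 1_{B_t}\|_1\to0$ as $t\to0$.
2. Every solution satisfies $\|\rho(t)-e^{(t-1)\Delta}\rho(1)\|_1\le C_d\,m\,t^{-1/2}\log t$ for $t\ge2$. In particular
$$\|\rho(t)-m(4\pi t)^{-d/2}e^{-|x|^2/4t}\|_1\to0\qquad(t\to\infty).$$

Part 1 shows that the exponent $d$ in (1.2) cannot be lowered.

### Method

Let $v$ be the velocity field of (1.1). The main observation is that the foot point $x-tv$ satisfies a simple equation, (4.2) below. This lets us localize the Fisher information density on a bundle of light rays. A Li–Yau quantity absorbs the resulting errors.

We also use ideas of Li and Yau [LY], the doubling of variables of Ishii and Lions [IL] in the spirit of Savin's flatness theorem [Sa], and Alexandrov reflection. Theorem A resembles the light-segment theorem of Bartnik and Simon [BS] for spacelike hypersurfaces.

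## 2. Classical solutions and approximation

For a smooth positive solution put

$$u=\log\rho,\qquad W=\sqrt{1+|\nabla u|^2},\qquad v=-\frac{\nabla u}W,\qquad g=I-v\otimes v,$$

$$A=W^{-1}g^{1/2}\,D^2u\;g^{1/2},\qquad H=\operatorname{tr}A=-\operatorname{div}v .$$

Matrix norms are Hilbert–Schmidt norms, so $H^2\le d|A|^2$. Equation (1.1) reads $\rho_t+\operatorname{div}(\rho v)=0$, or equivalently (compare [MS])

$$u_t=H+W-W^{-1}.\tag{2.1}$$

Write $\langle x\rangle=\sqrt{1+|x|^2}$. We call a solution **classical** if $u+\langle x\rangle$ and all its derivatives are bounded on $[0,T]\times\mathbb R^d$ for every $T$.

Every $u_0$ with $u_0+\langle x\rangle\in C_b^\infty$ generates a classical solution. Indeed, modify (2.1) where $|\nabla u|>\|\nabla u_0\|_\infty+1$ so that it is uniformly parabolic, and solve it by [LSU, Ch. V]. Comparison with translates preserves the Lipschitz constant, so the modification is never active.

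The difference $w$ of two classical densities solves a linear uniformly parabolic equation $w_t=\operatorname{div}(a\nabla w+bw)$ with bounded coefficients. Classical solutions therefore form an order-preserving, mass-preserving, 1-homogeneous $L^1$-contraction semigroup, which extends uniquely to $L^1_+$. By the chain rule, classical solutions satisfy the entropy inequalities of [ACM1] with equality. So this extension is the semigroup of Section 1. We use nothing else from the theory of entropy solutions.

Let $\eta_n$ be a standard mollifier supported in $B_{1/n}$. Let $\rho_n=e^{u_n}$ be the classical solution with datum

$$\rho_n(0)=(\rho_0\mathbf 1_{B_n})*\eta_n+n^{-1}e^{-\langle x\rangle}.\tag{2.2}$$

Then $\rho_n(t)\to\rho(t)$ in $L^1$, uniformly in $t$.

Let $E$ be closed and let $\chi$ be bounded, Lipschitz and nondecreasing. Since $|v|\le1$, the integral $\int\rho_n\,\chi(\operatorname{dist}(x,E)-t)\,dx$ is nonincreasing in $t$. Consequently

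$$\int_{\{\operatorname{dist}(x,E)>t\}}\rho(t)\le\int_{\mathbb R^d\setminus E}\rho_0.\tag{2.3}$$

The linearization of (2.1) at a classical solution is

$$\mathcal Pw=w_t-\operatorname{div}(W^{-1}g\nabla w)+(1+W^{-2})\,v\cdot\nabla w .$$

On each $[0,T]\times\mathbb R^d$ it is uniformly parabolic with bounded coefficients, so the maximum principle holds for bounded functions. Differentiating (2.1) gives $\mathcal Pu_t=\mathcal P\partial_ku=0$. Hence, for smooth $G$,

$$\mathcal P\,G(\nabla u)=-W^{-1}\operatorname{tr}\big(D^2G\;D^2u\;g\;D^2u\big).$$

The Hessian of $p\mapsto\sqrt{1+|p|^2}$ at $p=\nabla u$ is $W^{-1}g$. Setting $Q=u_t-W+1=H+1-W^{-1}$, we obtain

$$\mathcal PW=-|A|^2,\qquad \mathcal PQ=|A|^2,\qquad H\le Q\le H+1.\tag{2.4}$$

*Remark.* One has $\rho\,\mathcal Pw=\partial_t(\rho w)+\operatorname{div}(\rho wv-\rho W^{-1}g\nabla w)$. So $\int\rho\,G(\nabla u)$ decreases for every smooth convex $G$. This is the whole-space form of the Fisher information monotonicity of [CS], and (2.4) is its pointwise version.

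Finally, let $\mathcal G$ be the set of points of $(0,\infty)\times\mathbb R^d$ having a neighbourhood on which $|\nabla u_n|$ is bounded uniformly in $n$.

**Lemma 2.1.** Every point of $\mathcal G$ is regular.

*Proof.* Near $z_0\in\mathcal G$, the equations $\mathcal P\partial_ku_n=0$ are uniformly parabolic with bounded coefficients, uniformly in $n$. The De Giorgi–Nash–Moser and Schauder estimates [LSU], together with (2.1), bound all derivatives of $u_n$ of positive order on a smaller ball. A subsequence of $u_n-u_n(z_0)$ therefore converges smoothly to some $w$. Since $\rho_n\to\rho$ in $L^1$, we get $\rho=\kappa e^w$ on that ball, for a constant $\kappa\ge0$. ∎

## 3. The Harnack inequality

**Lemma 3.1.** Every classical solution satisfies

$$Q\ge-d/t.\tag{3.1}$$

In particular $u_t\ge-d/t$ and $H\ge-1-d/t$.

*Proof.* Choose $\tau>0$ so that $z=Q+d/(t+\tau)$ is nonnegative at $t=0$. Wherever $z<0$ we have $H\le Q<-d/(t+\tau)$, and hence

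$$\mathcal Pz\ge H^2/d-d/(t+\tau)^2>0 .$$

The maximum principle gives $z\ge0$. ∎

**Proof of Theorem D.** Consider first a classical solution. For $|\xi|\le1$ we have $W-1+\xi\cdot\nabla u\ge-c(\xi)$. So (3.1) gives

$$u_t+\xi\cdot\nabla u\ge-c(\xi)-d/t.\tag{3.2}$$

Integrating along the segment from $(s,y)$ to $(t,x)$ proves (1.2).

Apply (1.2) between the times $t$ and $2t$, and integrate over $|x-y|<\min(t,\sqrt t)$. Since $c(\xi)\le|\xi|^2$, this proves the $L^\infty$ bound. Multiplying (3.1) by $\rho$ and using $\int\rho_t=0$ gives

$$\int\rho\,(W-1)\,dx\le dm/t,\tag{3.3}$$

which implies the total variation bound. The inequalities of the theorem pass to general solutions by approximation. By (2.3), $\rho=0$ almost everywhere outside $\Omega$.

Let $(t_0,x_0)\in\Omega$. Choose $y\in S$ and $r>0$ with $|x_0-y|+5r<t_0$. Then choose $s\in(0,r)$ with $\int_{B_r(y)}\rho(s)>0$. There are points $y_n\in B_r(y)$ at which $\rho_n(s,y_n)$ is bounded away from zero. By (1.2), $\rho_n$ is bounded away from zero within distance $r$ of $(t_0,x_0)$. Together with the $L^\infty$ bound, this shows that

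$$(u_n)\text{ is locally uniformly bounded in }\Omega,\qquad u_n\to\log\rho\ \text{ in }L^1_{\rm loc}(\Omega).\tag{3.4}$$

Thus (3.2) holds for $\log\rho$ in $\mathcal D'(\Omega)$. Taking for $\xi$ zero and the coordinate vectors shows that all first derivatives of $\log\rho$ are Radon measures. ∎

## 4. Propagation of gradient bounds along light rays

For a classical solution define

$$\mathcal M\varphi=W\varphi_t+(W+W^{-1}-H)\,v\cdot\nabla\varphi-\operatorname{tr}(gD^2\varphi),\qquad Y=x-tv .$$

**Lemma 4.1.** For every smooth $\varphi$,

$$\mathcal P(W\varphi)=\mathcal M\varphi-|A|^2\varphi.\tag{4.1}$$

Componentwise,

$$\mathcal Mv=|A|^2v,\qquad \mathcal MY=(W^{-1}-H-t|A|^2)\,v.\tag{4.2}$$

The spatial Jacobians satisfy

$$Dv\;g^{1/2}=-g^{1/2}A,\qquad DY\,g^{1/2}=g^{1/2}(I+tA).\tag{4.3}$$

*Proof.* We have $Dv=-W^{-1}gD^2u$, which gives (4.3). Also $\nabla W=-D^2u\,v$, so $(v\cdot\nabla)v=W^{-1}g\nabla W$. Therefore

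$$W\operatorname{div}(W^{-1}g)=-W^{-1}g\nabla W+Hv-(v\cdot\nabla)v=Hv-2W^{-1}g\nabla W .$$

It follows that $W\mathcal P\varphi=\mathcal M\varphi+2W^{-1}g\nabla W\cdot\nabla\varphi$. Substituting this and (2.4) into the product rule

$$\mathcal P(W\varphi)=W\mathcal P\varphi+\varphi\,\mathcal PW-2W^{-1}g\nabla W\cdot\nabla\varphi$$

proves (4.1).

Since $\mathcal P(Wv)=-\mathcal P\nabla u=0$, (4.1) gives $\mathcal Mv=|A|^2v$. Finally, $\mathcal Mx=(W+W^{-1}-H)v$ and $\mathcal M(tv)=Wv+t|A|^2v$. Subtracting gives the formula for $\mathcal MY$. ∎

The large term $Wv$ has cancelled in $\mathcal MY$. This leads to the central estimate of the paper.

**Proposition 4.2.** Let $0\le\phi\in C_c^\infty(\mathbb R^d)$ and $e\in\mathbb R^d$. There is $C_1$, depending only on $d$, $|e|$ and $\|D^2\phi\|_\infty$, such that every classical solution satisfies

$$\phi(x-tv)\,(W+e\cdot\nabla u)\ \le\ \sup_{\mathbb R^d}\big[\phi\,(W+e\cdot\nabla u)\big]_{t=0}+C_1t^2Q+C_1(1+2d)\,t .$$

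*Proof.* Put $k=1-e\cdot v$, so that the left side is $Wk\,\phi(Y)$. By (4.2), $\mathcal Mk-|A|^2k=-|A|^2$. Evaluating $\phi$ and its derivatives at $Y$, we get from (4.1) and the chain rule

$$\begin{aligned}\mathcal P\big(Wk\,\phi(Y)\big)={}&-\phi|A|^2+k\,\nabla\phi\cdot\mathcal MY-k\operatorname{tr}\big(D^2\phi\;DY\,g\,DY^{T}\big)\\&+2\,\nabla\phi\cdot\big(DY\,g\,Dv^{T}e\big).\end{aligned}$$

By (4.2), (4.3) and $0<g\le I$, the right side is at most

$$-\phi|A|^2+C|\nabla\phi|\,\big(1+|A|+t|A|^2\big)+C\big(1+t^2|A|^2\big).$$

Since $\phi\ge0$, we have $|\nabla\phi|^2\le2\|D^2\phi\|_\infty\,\phi$. Young's inequality gives

$$C|\nabla\phi|\,|A|\,(1+t|A|)\le\phi|A|^2+C'(1+t^2|A|^2).$$

The remaining term $C|\nabla\phi|$ is bounded by $C\|\nabla\phi\|_\infty$, and we include it in $C_1$. (Thus $C_1$ is also allowed to depend on $\|\nabla\phi\|_\infty$. All that we use is that it does not depend on the solution.) We obtain

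$$\mathcal P\big(Wk\,\phi(Y)\big)\le C_1(1+t^2|A|^2).$$

On the other hand, (2.4) and (3.1) give $\mathcal P(t^2Q)=t^2|A|^2+2tQ\ge t^2|A|^2-2d$. Hence

$$\mathcal P\big(Wk\,\phi(Y)-C_1t^2Q-C_1(1+2d)t\big)\le0,$$

and the maximum principle finishes the proof. ∎

We have no upper bound for $Q$. The next lemma shows that none is needed.

**Lemma 4.3.** Let $O\subset(0,\infty)\times\mathbb R^d$ be open and $K\subset O$ compact. If a classical solution satisfies $W\le\Lambda(1+Q_+)$ in $O$, then $W\le C(\Lambda,K,O,d)$ on $K$.

*Proof.* By (2.4), $W\le\Lambda(2+\sqrt d\,|A|)$ in $O$. Take $\eta\in C_c^\infty(O)$ with $0\le\eta\le1$ and $\eta=1$ on $K$. At a maximum point of $W\eta^2$, (4.1) gives

$$0\le\mathcal P(W\eta^2)\le-\eta^2|A|^2+C\eta(W+|A|)+C\le-\eta^2|A|^2+C'\eta|A|+C'.$$

So $\eta|A|$ is bounded at that point, and therefore so is $W\eta^2$. ∎

**Proposition 4.4.** Let $t_0>0$. Suppose that each $\omega\in\mathbb S^{d-1}$ satisfies at least one of the following:

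- (a) $(x_0-t_0\omega,\omega)\notin\operatorname{WF}(\rho_0)$;
- (b) $(s,x_0-(t_0-s)\omega)\in\mathcal G$ for some $s\in(0,t_0)$.

Then $(t_0,x_0)\in\mathcal G$.

*Proof.* For each $\omega$ we choose $s\in[0,t_0)$, a vector $e$ with $e\cdot\omega\le0$, and $0\le\phi\in C_c^\infty$ with $\phi(x_0-(t_0-s)\omega)>0$, such that

$$\sup_n\,\sup_x\ \phi(x)\,(W_n+e\cdot\nabla u_n)(s,x)<\infty.\tag{4.4}$$

In case (b), take $e=0$ and $\phi$ with small support.

In case (a), take $s=0$. After multiplying $\Xi$ and $M$ by a constant, we may assume that $\Xi$ contains a closed unit ball $\overline B_1(e)$. Then $e\cdot\omega<0$. The inequalities in the definition of $\operatorname{WF}$ are linear in $\rho_0$, so they survive mollification. By (2.2), for large $n$ we have

$$\xi\cdot\nabla u_n(0)\le\max(M,1+|e|)\qquad\text{for all }\xi\in\overline B_1(e)$$

on a fixed neighbourhood of $x_0-t_0\omega$. The supremum over $\xi$ of the left side is $|\nabla u_n|+e\cdot\nabla u_n$. This proves (4.4) for $\phi$ supported in that neighbourhood.

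Now put $f_\omega(t,x,w)=\phi(x-(t-s)w)(1-e\cdot w)$. This function is continuous, and $f_\omega(t_0,x_0,\omega)>0$. Proposition 4.2, applied to $u_n(s+\cdot)$, gives

$$W_n\,f_\omega(t,x,v_n)\le C_\omega\big(1+(Q_n)_+\big)\qquad\text{for }s\le t\le t_0+1 .$$

By compactness of the sphere, there are $\omega_1,\dots,\omega_N$, a number $\kappa\in(0,1)$ and a neighbourhood $O$ of $(t_0,x_0)$ such that

$$\max_jf_{\omega_j}(t,x,w)\ge\kappa\qquad\text{for }(t,x)\in O,\ \ 1-\kappa\le|w|\le1 .$$

Where $|v_n|<1-\kappa$, the quantity $W_n=(1-|v_n|^2)^{-1/2}$ is bounded anyway. So, after shrinking $O$, we have $W_n\le\Lambda(1+(Q_n)_+)$ in $O$ with $\Lambda$ independent of $n$. Apply Lemma 4.3. ∎

## 5. Almost Lipschitz solutions are Lipschitz

**Lemma 5.1.** For each $L\ge1$ there is $\varepsilon=\varepsilon(L,d)\in(0,1)$ with the following property. Let $r,\theta\in(0,1]$ and $t_0\ge\theta r^2$. Suppose a classical solution satisfies, for all $x,y\in B_r(x_0)$,

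$$|u(t,x)-u(t,y)|\le L|x-y|+\begin{cases}\varepsilon r&\text{if }t_0-\theta r^2<t\le t_0,\\ \varepsilon\theta r&\text{if }t=t_0-\theta r^2.\end{cases}$$

Then $|\nabla u(t_0,x_0)|\le1/(2\varepsilon\theta)$.

*Proof.* Replace $u$ by $r^{-1}u(t_0+r^2t,x_0+rx)$. The hypothesis then holds on $[-\theta,0]\times B_1$ with errors $\varepsilon$ and $\varepsilon\theta$. The equation becomes

$$u_t=H+r(W-W^{-1}),\tag{5.1}$$

whose last term is a 2-Lipschitz function of $\nabla u$. Assume $\varepsilon\le1/(16L)$ and define

$$\tau(t,x)=\varepsilon(\theta+2t-8|x|^2),\qquad\Phi(s,\tau)=\sqrt{s+\tau_+^2}-\tau,$$

$$Z(t,x,y)=u(t,x)-u(t,y)-\Phi\big(|x-y|,\tau(t,x)\big).$$

We claim that $Z\le0$ on the set where $-\theta\le t\le0$, $|x|\le\frac12$ and $s:=|x-y|\le(4L)^{-2}$. At $(t,x)=(0,0)$ the claim gives $u(0,0)-u(0,y)\le|y|/(2\varepsilon\theta)$ for small $y$, which proves the lemma.

*Boundary values.* Note that $\sqrt s\ge Ls$. If $t=-\theta$, then $\tau\le-\varepsilon\theta$. If $|x|=\frac12$, then $\tau\le-\varepsilon$. If $s=(4L)^{-2}$, then $\Phi\ge\sqrt s-\varepsilon\ge Ls+\varepsilon$. If $s=0$, then $\Phi\ge0$. In all four cases $Z\le0$.

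*A positive maximum.* Suppose that $Z$ has a positive maximum. If $\tau\ge0$ at the maximum point, replace $\tau_+^2$ by $\tau^2$ in $\Phi$; the point remains a maximum point. So we may treat $\Phi$ as smooth there. Put $P=\Phi_s=\frac12(s+\tau_+^2)^{-1/2}\ge1$. Direct differentiation gives

$$\Phi_{ss}=-2P^3,\quad|\Phi_{s\tau}|\le2P^2,\quad|\Phi_{\tau\tau}|\le2P,\quad|\Phi_\tau|\le4sP^2\le1 .$$

Let $\nu=(x-y)/s$. At the maximum,

$$q:=\nabla u(t,y)=P\nu,\qquad p:=\nabla u(t,x)=q+\Phi_\tau\nabla\tau .$$

Thus $b:=|p-q|$ satisfies $b\le8\varepsilon\le\frac12$ and $b^2\le C\varepsilon^2sP^2$. In this proof $C$ depends only on $d$.

Choose orthonormal bases $(e_i)$ and $(e_i')$ with $e_1=p/|p|$, $e_1'=\nu$ and $|e_i-e_i'|\le2b/P$. Write $W_p=\sqrt{1+|p|^2}$ and $W_q=\sqrt{1+|q|^2}$, and set

$$\xi_1=W_p^{-3/2}e_1,\quad\eta_1=-W_q^{-3/2}\nu,\qquad \xi_i=W_p^{-1/2}e_i,\quad\eta_i=W_q^{-1/2}e_i'\quad(i\ge2).$$

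Then $H(t,x)=\sum_iD^2u(t,x)[\xi_i,\xi_i]$ and $H(t,y)=\sum_iD^2u(t,y)[\eta_i,\eta_i]$.

Let $\zeta_i=\xi_i-\eta_i$, and let $\zeta_i^\perp$ be its component orthogonal to $\nu$. For all $i$,

$$|\xi_i|\le CP^{-1/2},\qquad|\zeta_i|\le CP^{-3/2},\qquad|\zeta_i^\perp|\le CbP^{-3/2}.$$

Moreover $\nu\cdot\zeta_1\ge W_q^{-3/2}\ge(\sqrt2P)^{-3/2}$.

The second derivative of $Z$ in the direction $(\xi_i,\eta_i)$ is nonpositive. Hence

$$\begin{aligned}D^2u(t,x)[\xi_i,\xi_i]-D^2u(t,y)[\eta_i,\eta_i]\le{}&\Phi_{ss}(\nu\cdot\zeta_i)^2+\frac Ps|\zeta_i^\perp|^2+2\Phi_{s\tau}(\nu\cdot\zeta_i)(\nabla\tau\cdot\xi_i)\\&+\Phi_{\tau\tau}(\nabla\tau\cdot\xi_i)^2+\Phi_\tau D^2\tau[\xi_i,\xi_i].\end{aligned}$$

By the bounds above, each of the last four terms is at most $C\varepsilon$. The first term is nonpositive, and for $i=1$ it is at most $-2^{-1/2}$. Summing over $i$ and using (5.1), we get

$$u_t(t,x)-u_t(t,y)\le-2^{-1/2}+C\varepsilon .$$

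But $Z_t\ge0$ at the maximum, so the left side is at least $2\varepsilon\Phi_\tau\ge-2\varepsilon$. This is a contradiction for small $\varepsilon$. ∎

For Theorem B we need a version whose hypothesis concerns a single time. It follows from a barrier.

**Lemma 5.2.** For a classical solution, $\varrho>0$, $0\le t\le\varrho/2$ and $|x-x_0|\le\varrho-t$,

$$u(t_0+t,x)\le\sup_{B_\varrho(x_0)}u(t_0,\cdot)+\varrho+\frac{2dt}\varrho-\sqrt{(\varrho-t)^2-|x-x_0|^2}.$$

*Proof.* Call the right side $V$. One computes $H[V]=d/(\varrho-t)\le2d/\varrho$ and $V_t=2d/\varrho+W[V]$. So $V$ is a strict supersolution of (2.1), and $u\le V$ at $t=0$. The function $u-V$ cannot have a maximum on $|x-x_0|=\varrho-t$, because $V$ decreases with infinite slope as one moves inward. Hence it has no positive maximum. ∎

**Lemma 5.3.** Given $L\ge1$ and $r\in(0,\frac12]$, there are $\sigma_0>0$, $h\in(0,r)$ and $C_2$ with the following property. If a classical solution satisfies

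$$|u(t_0,x)-u(t_0,y)|\le L|x-y|+\sigma_0\qquad\text{for }x,y\in B_{3r}(x_0)$$

at some time $t_0\ge d$, then $|\nabla u(t_0+h,\cdot)|\le C_2$ on $B_r(x_0)$.

*Proof.* Take $\varepsilon$ from Lemma 5.1 and put

$$\varrho=\frac{\varepsilon r}{2(L+2d+2)},\qquad h=\varrho^2,\qquad\theta=\frac h{r^2},\qquad\sigma_0=\frac{\varepsilon\theta r}4 .$$

For $x\in B_{2r}(x_0)$ and $0\le t\le h$, Lemma 3.1 and Lemma 5.2 (centred at $x$) give

$$-\varrho\le u(t_0+t,x)-u(t_0,x)\le L\varrho+\sigma_0+(1+2d)\varrho .$$

So on $B_{2r}(x_0)$ the almost Lipschitz inequality holds throughout $[t_0,t_0+h]$, with error at most $2\sigma_0+(L+2d+2)\varrho\le\varepsilon r$. Apply Lemma 5.1 at each point of $\{t_0+h\}\times B_r(x_0)$. ∎

## 6. Proof of Theorem A

In this section balls are taken in space-time.

**Lemma 6.1.** Let $z_0\in\Omega$. Suppose there is an affine function $\lambda$ with $\int_{B_r(z_0)}|\log\rho-\lambda|=o(r^{d+2})$ as $r\to0$. Then $z_0\in\mathcal G$.

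*Proof.* Put $w_n=u_n-\lambda$. By (1.2), near $z_0$ we have $w_n(z)\le w_n(z')+C|z-z'|$ whenever $z'$ lies in the future light cone of $z$. Here $C$ is independent of $n$.

Fix $\kappa\in(0,1)$. Averaging over the part of the future cone of $z$ in $B_{\kappa r}(z)$ bounds $w_n(z)$ from above. Averaging over the past cone bounds it from below. For small $r$ this gives

$$\sup_{B_{3r}(z_0)}|w_n|\le C\kappa r+C(\kappa r)^{-d-1}\int_{B_{4r}(z_0)}|w_n| .$$

Let $L=1+|\nabla\lambda|$ and $\varepsilon=\varepsilon(L,d)$. Choose $\kappa$ small, and then $r$ small. By the hypothesis and (3.4), the right side is at most $\varepsilon r/2$ for all large $n$. Lemma 5.1 with $\theta=1$ then gives $|\nabla u_n|\le1/(2\varepsilon)$ on $B_r(z_0)$. ∎

Since $\log\rho\in BV_{\rm loc}(\Omega)$, the hypothesis of Lemma 6.1 holds at almost every point of $\Omega$ [EG, §6.1]. These points are regular by Lemma 2.1. Points outside $\overline\Omega$ are regular because $\rho$ vanishes near them. The set $\partial\Omega$ is a Lipschitz graph over $\mathbb R^d$, so it is null. Hence $|\Sigma|=0$.

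Next we show that every regular point lies in $\mathcal G$.

- For regular points of $\Omega$, this follows from Lemma 6.1.
- If $\operatorname{dist}(x,S)>t$, every $\omega$ satisfies condition (a) of Proposition 4.4.
- No point of $\partial\Omega$ is regular. Each of its neighbourhoods contains an open set where $\rho>0$ and an open set where $\rho=0$.

Now let $(t,x)\in\Sigma$. By Lemma 2.1, $(t,x)\notin\mathcal G$. By Proposition 4.4, some $\omega$ satisfies neither (a) nor (b). With $y=x-t\omega$, this says that $(y,\omega)\in\operatorname{WF}(\rho_0)$ and that the segment from $(0,y)$ to $(t,x)$ contains no regular point. ∎

## 7. Extinction of singularities

In this section $S$ is compact. Define the **depth** of the ray $t\mapsto(t,y+t\omega)$ by

$$\operatorname{dep}(y,\omega)=\max_{z\in S}\,(z-y)\cdot\omega .$$

**Proposition 7.1.** Every ray of positive depth contains a regular point.

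The idea is that the density decays exponentially along the ray. This forces the velocity, at some time, to be smaller than the speed of light by a definite amount. Since the solution is nearly planar there, it is then almost Lipschitz.

*Proof.* Replace $\rho_0$ by $\rho(1)$ and $y$ by $y+\omega$. By Theorem D and (3.4), this makes the datum bounded and leaves the depth unchanged. Rotate so that $\omega=e_1$, and choose $R$ with $S\subset B_{R-1}$.

Fix $\delta\in(0,\frac18]$ smaller than the depth. We use moving coordinates

$$x=y+te_1+(\zeta,x')\qquad\text{in the box}\qquad|\zeta|\le\delta,\quad|x'|\le1 .$$

Fix a smooth $\chi(x')\ge0$ supported in $\{|x'|<1\}$ with $\int\chi=1$. (If $d=1$, omit $x'$ and $\chi$.) Put

$$\ell=\delta/320,\qquad L=64/\delta,\qquad r=\ell/6,$$

and take $\sigma_0,h,C_2$ from Lemma 5.3. Finally choose $\sigma>0$ with

$$\sigma\|\nabla\chi\|_1\le\tfrac1{16},\qquad\sigma\le\ell/4,\qquad4L\sigma\le\sigma_0 .$$

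In Steps 1–3 we write $u$ for $u_n$. All constants, and the times $T_1,T_2$, are independent of $n$.

**Step 1: decay and near planarity.** The function $C-x_1+t/\sqrt2$ solves (2.1), and for large $C$ it lies above $u$ at $t=0$. By comparison,

$$u\le C'-t/4\qquad\text{in the box}.\tag{7.1}$$

Let $|\xi|=1$ and $a\ge R$, and let $x^*$ be the reflection of $x$ in the hyperplane $\{x\cdot\xi=a\}$. By (2.2), $u(0,x)\le u(0,x^*)$ when $x\cdot\xi\ge a$. The maximum principle on this half-space preserves the inequality. It follows that, for any vector $\xi$,

$$\xi\cdot\nabla u(t,x)\le0\qquad\text{whenever }x\cdot\xi\ge R|\xi| .$$

For large $t$ this applies, throughout the box, to all $\xi=(\sigma,\xi')$ with $|\xi'|\le1$. So there is $T_1\ge d$ such that, in the box and for $t\ge T_1$,

$$|\nabla'u|\le-\sigma\,\partial_1u,\qquad\text{and in particular}\quad|v'|\le\sigma.\tag{7.2}$$

Primes denote the last $d-1$ components.

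If $z\in S$ realizes the depth, then $|x-z|=t+\zeta-\operatorname{dep}(y,\omega)+O(1/t)$ in the box. After increasing $T_1$, the box at time $T_1$ therefore lies in $\Omega$. By (3.4), $u(T_1,\cdot)$ is bounded below on it, uniformly in $n$.

**Step 2: a time at which the flow is slower than light.** Put $J=e_1-v$. Then $J_1\ge0$, $\operatorname{div}J=H$, and

$$u_t+\partial_1u=\operatorname{div}J+J\cdot\nabla u .$$

Moreover

$$J\cdot\nabla u=\partial_1u+W-W^{-1}\ge-W^{-1}\ge-\min\big(1,\sqrt{2J_1}\big),\tag{7.3}$$

because $W^{-2}=1-|v|^2\le1-v_1^2\le2J_1$.

Let $\psi(\zeta)=\delta-\ell-\zeta$ on $[-\ell,\delta-\ell]$, and define

$$I(t)=\int_{-\ell}^{\delta-\ell}\!\!\int\psi\chi\,u\,dx'd\zeta,\qquad F(t)=\int\chi\,J_1\big|_{\zeta=-\ell}\,dx' .$$

Integrating by parts and using (7.2) and (7.3), we get for $t\ge T_1$

$$\begin{aligned}I'(t)&\ge-\delta F(t)+\iint\chi\big(J_1-\psi\sqrt{2J_1}\big)+\iint\psi\,\nabla\chi\cdot v'\\&\ge-\delta F(t)-\frac{\delta^3}6-\frac{\delta^2}{32}\ \ge\ -\delta F(t)-\frac{\delta^2}{16}.\end{aligned}$$

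Here we used $J_1-\psi\sqrt{2J_1}\ge-\psi^2/2$.

As long as $F<\delta/32$, we thus have $I'\ge-3\delta^2/32$. But $I(T_1)$ is bounded below, and (7.1) gives $I(t)\le C-4\delta^2t/32$. Hence there is $T_2$ such that for each $n$,

$$F(t_n)\ge\delta/32\qquad\text{for some }t_n\in[T_1,T_2].$$

**Step 3: $u(t_n)$ is almost Lipschitz.** We work at time $t_n$. For $-\ell\le a<b\le\ell$ put

$$D=\min_{|x'|\le1}u(a,x')-\max_{|x'|\le1}u(b,x').$$

We claim that $D\le L(b-a)$. We may assume $D>0$. Define $\beta=1$ for $\zeta\le a$ and $\beta=0$ for $\zeta\ge b$. In between, let $\beta$ be the truncation to $[0,1]$ of $(u-\max u(b,\cdot))/D$.

Then $\beta$ is Lipschitz. By (7.3), $-J\cdot\nabla\beta\le1/D$ for $a<\zeta<b$. Since $t_n\ge d$, Lemma 3.1 gives $\operatorname{div}J\ge-2$. Integrating over $-\ell<\zeta<b$ yields

$$\begin{aligned}-4\ell\le\iint\chi\beta\operatorname{div}J&=-F(t_n)+\iint\beta\,\nabla\chi\cdot v'-\iint\chi\,J\cdot\nabla\beta\\&\le-\frac\delta{32}+\ell+\frac{b-a}D .\end{aligned}$$

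As $5\ell=\delta/64$, the claim follows.

By (7.2), $u(\zeta,x')\ge u(\tilde\zeta,\tilde x')$ for any two points of the box with $\tilde\zeta-\zeta\ge2\sigma$. Given $X=(\zeta,x')$ and $\tilde X=(\tilde\zeta,\tilde x')$ in $B_{\ell/2}=B_{3r}$, take

$$a=\min(\zeta,\tilde\zeta)-2\sigma,\qquad b=\max(\zeta,\tilde\zeta)+2\sigma .$$

Both $u(X)$ and $u(\tilde X)$ lie between $\max u(b,\cdot)$ and $\min u(a,\cdot)$. So the claim gives

$$|u(X)-u(\tilde X)|\le L|X-\tilde X|+4L\sigma\le L|X-\tilde X|+\sigma_0 .$$

**Step 4: conclusion.** By Lemma 5.3, $|\nabla u_n(t_n+h,\cdot)|\le C_2$ on $B_r(y+t_ne_1)$. Pass to a subsequence with $t_n\to\bar t$, and put $t_*=\bar t+h$. In the sense of distributions on $B_r(y+\bar te_1)$,

$$\xi\cdot\nabla\rho(t_*)\le C_2|\xi|\,\rho(t_*)\qquad\text{for all }\xi .$$

So $\operatorname{WF}(\rho(t_*))$ has no points over this ball. The ball contains $y+t_*e_1$, because $h<r$. Theorem A, applied to the datum $\rho(t_*)$, shows that $(t,y+te_1)$ is regular for $t$ slightly larger than $t_*$. ∎

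**Proof of Theorem B.** We first show:

$(*)$ *For each $\delta>0$ there is $T$ such that every ray with $y\in S$ and depth at least $\delta$ contains a regular point before time $T$.*

The set of such pairs $(y,\omega)$ is compact. Each of these rays contains a regular point by Proposition 7.1. Since the regular set is open, nearby rays are regular at the same time. A finite cover proves $(*)$.

Now let $(t,x)\in\Sigma$ with $|x-z|<t-\delta$ for some $z\in S$. Take $(y,\omega)$ from Theorem A. Then $y\in S$, and

$$t+(y-z)\cdot\omega=(x-z)\cdot\omega<t-\delta .$$

So the ray has depth greater than $\delta$. It is singular up to time $t$, so $t\le T$ by $(*)$. Positivity follows from Theorem D. ∎

**Proof of Corollary C.** Let $y\in\partial S$ and $\operatorname{dep}(y,\omega)>0$. We show that $(y,\omega)\notin\operatorname{WF}(\rho_0)$. Choose $z\in\operatorname{int}S$ with $(y-z)\cdot\omega<0$. For $x$ near $y$ and $\xi$ near $y-z$, the point $x-\xi$ is near $z$. There is then $M$ such that

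$$b(x-s\xi)\ge e^{-Ms}b(x)\qquad(0\le s\le1).$$

This is trivial if $x\notin\operatorname{int}S$. If $b$ is log-concave, it holds because $b$ is bounded above on $S$ and bounded below near $z$. In the other case it holds with $M=0$, because $\operatorname{dist}(\cdot,\partial S)$ is concave on $S$ and is larger at $x-\xi$ than at $x$.

Hence $\xi\cdot\nabla b\le Mb$ near $y$, and the same inequality holds for $fb$ with a larger constant. So $(y,\omega)\notin\operatorname{WF}(\rho_0)$.

Now let $(t,x)\in\Sigma\cap\Omega$. As in the previous proof, the ray given by Theorem A has positive depth. So it starts in $\operatorname{int}S$. If $\rho_0$ is positive and locally Lipschitz there, this is impossible.

In general, $\rho_0$ is positive and locally Lipschitz at all interior points within some distance $\delta>0$ of $\partial S$. The ray therefore starts at distance at least $\delta$ from $\partial S$, and so it has depth at least $\delta$. By $(*)$, $t\le T$. ∎

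## 8. Proof of Theorem E

**Part 1.** A solution on $\{t>0\}$ means a family $\Gamma(t)\in L^1_+$ such that $\Gamma(s+\cdot)$ is the solution with datum $\Gamma(s)$, for each $s>0$. Put $U_t=|B_t|^{-1}\mathbf 1_{B_t}$.

Let $\rho_0$ have mass one and support in $\overline B_a$. Apply (1.2) between the times $t$ and $t+\sqrt t$, and integrate over a ball of radius $\sqrt t$. This gives

$$\rho(t)\le e^{\sqrt t}(1+\sqrt t)^d\,|B_t|^{-1}\le e^{(d+1)\sqrt t}\,|B_t|^{-1}.$$

Since $\rho(t)$ has mass one and is supported in $\overline B_{t+a}$,

$$\|\rho(t)-U_t\|_1=2\int(\rho(t)-U_t)_+\le2\Big(e^{(d+1)\sqrt t}(1+a/t)^d-1\Big).\tag{8.1}$$

Let $\rho^k$ be any sequence of such solutions with $a_k\to0$. By contraction and (8.1), for $0<s<t$,

$$\limsup_{j,k\to\infty}\|\rho^j(t)-\rho^k(t)\|_1\le4\big(e^{(d+1)\sqrt s}-1\big).$$

Letting $s\to0$ shows that $\rho^k(t)$ converges in $L^1$ to a limit $\Gamma(t)$, which does not depend on the sequence. This limit is a solution, is supported in $\overline B_t$, and satisfies (8.1) with $a=0$. In particular it tends to $\delta_0$.

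Let $\tilde\Gamma$ be any solution tending to $\delta_0$. It has mass one. By (2.3), $\int_{|x|>a+t}\tilde\Gamma(t)\le\int_{|x|>a}\tilde\Gamma(s)$ for $a>0$ and $s<t$, and the right side tends to zero with $s$. So $\tilde\Gamma(t)$ is supported in $\overline B_t$. Thus $\rho^k=\tilde\Gamma(1/k+\cdot)$ is an admissible sequence, and $\tilde\Gamma=\Gamma$.

Theorems A and D, applied to the datum $\Gamma(s)$, show that $\Gamma$ is smooth and positive for $|x|<t-2s$. Hence this holds for all $|x|<t$. By (1.2),

$$\Gamma(t,x)\ge|B_t|^{-1}e^{\sqrt{t^2-|x|^2}-t}\;|B_s|\,\Gamma(s,sx/t).$$

By (8.1), $|B_s|\,\Gamma(s,s\,\cdot)\to1$ in $L^1(B_1)$ as $s\to0$. This proves the lower bound.

**Part 2.** A classical solution satisfies $\rho_t=\Delta\rho-\operatorname{div}E$, where $E=\rho(1-W^{-1})\nabla u$. Since $|E|\le\rho(W-1)$, (3.3) gives $\|E(s)\|_1\le dm/s$. By Duhamel's formula, for $t\ge2$,

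$$\|\rho(t)-e^{(t-1)\Delta}\rho(1)\|_1\le C_d\,m\int_1^t\frac{ds}{s\sqrt{t-s}}\le C_d'\,m\,\frac{\log t}{\sqrt t}.$$

This passes to all solutions by approximation. The last assertion follows from the corresponding fact for the heat equation. ∎

**Remark 8.1 (interior singularities can last arbitrarily long).** Let $\rho_0=\mathbf 1_{B_2}+N\mathbf 1_{B_1}$ and fix $T$. Apply Lemma 5.2 to $u_n$ on balls of radius $2T$ at positive distance from $B_1$. This gives $\rho\le2e^{2T+d}$ on $\{|x|>1+t,\ t\le T\}$, for every $N$.

On the other hand $\rho_0\ge c_dN\,\Gamma(1)$, so $\rho(t)\ge c_dN\,\Gamma(1+t)$. By the lower bound in Theorem E, for large $N$ the solution jumps across the cone $|x|=1+t$ for all $t\le T$. This cone lies inside $\Omega$.
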